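\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\gap}{\mathtt{gap}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title[Uniform lower bounds for Potts and colorings]{Mixing time for the Potts model and proper colorings: a uniform lower bound for all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ding and Peres proved that Glauber dynamics for the zero-field ferromagnetic Ising model needs order $n\log n$ steps to mix on every graph with $n$ vertices. They conjectured the same for the Potts model, for proper colorings, and for the Ising model in an arbitrary field. We prove all three statements. For the ferromagnetic $q$-state Potts model with arbitrary couplings, and for proper $q$-colorings, the mixing time on any graph is at least $c_q\,n\log n$. For colorings with $q\ge(1+\epsilon)\Delta$, where $\Delta$ is the maximum degree, the constant depends only on $\epsilon$. These two models are not monotone. In place of monotonicity we use analytic continuation in time to extend a variance bound beyond the range where coupling applies.
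\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a spin system on a finite graph with $n$ vertices, that is, a probability measure on assignments of spins to the vertices. One step of its Glauber dynamics picks a uniform vertex and resamples the spin there from its conditional law given all other spins. Many results show that this chain mixes in $O(n\log n)$ steps; see \cite{Jerrum,CLV,BCC} for colorings and the Potts model. We ask whether it can ever be faster.

After $o(n\log n)$ steps, $n^{1-o(1)}$ vertices have never been updated. This does not settle the question, because the updated spins could conceal the bias of the others. Already for independent fair spins, mixing occurs at half the coupon collecting time \cite{Aldous}. Dyer, Goldberg and Jerrum \cite{DGJ} proved a lower bound of order $n\log n$ for colorings of a path. Hayes and Sinclair \cite{HS} proved one for all spin systems on graphs of bounded degree $\Delta$. Their constant is of order $1/(\Delta\log^2\Delta)$, or $1/(\Delta\log\Delta)$ without hard constraints. They also built dynamics with mixing time $O(n\log n/\log\Delta)$, so the degree cannot be removed in general. Ding and Peres \cite{DP} removed it for the zero-field ferromagnetic Ising model, with constant $1/4$, improved to $1/2$ in a later appendix. Both of their proofs rely on the monotone coupling. They conjectured analogues for the Ising model in a field, the Potts model and proper colorings, and noted that the last two would require a different method. To our knowledge, \cite{HS} has remained the best general bound for those two models.

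In this paper we prove the three conjectured bounds.

\bigskip
\noindent{\bf Definitions.} Let $G=(V,E)$ be a graph with $|V|=n$, and let $Q=\{1,\dots,q\}$ with $q\ge2$. The \emph{ferromagnetic Potts model} with couplings $J=\{J_{uv}\ge0:uv\in E\}$ is the measure on $Q^V$ given by
\begin{equation}\label{eq-potts}
\mu(\sigma)\propto\exp\Big(\sum_{uv\in E}J_{uv}\one\{\sigma_u=\sigma_v\}\Big)\,.
\end{equation}
We put $J_{uv}=0$ when $uv\notin E$. If $G$ is $q$-colorable, the \emph{coloring model} is the uniform measure on those $\sigma\in Q^V$ with $\sigma_u\ne\sigma_v$ for every edge $uv$.

For any probability measure $\mu$ on $Q^V$, let $\Omega$ be its support. Let $\pi_v(\cdot\mid x)$ be the conditional law of the spin at $v$, given that the other spins agree with $x\in\Omega$. Let $P_v$ be the kernel that resamples the spin at $v$ from this law. The \emph{Glauber dynamics} has kernel $P=\frac1n\sum_vP_v$, and its \emph{mixing time} is
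\[
\tmix=\min\Big\{k:\ \max_{x\in\Omega}\|P^k(x,\cdot)-\mu\|_{\rm TV}\le\tfrac14\Big\}\,.
\]
This is infinite when the chain is reducible.

Our main result is the following.

\begin{maintheorem}\label{thm-main}
There is an absolute constant $c>0$ such that the following hold for every $q\ge2$ and all $n\ge n_0(q)$.
\begin{enumerate}
\item[(i)] For the Potts model \eqref{eq-potts} on any $n$-vertex graph, with any nonnegative couplings,
\[\tmix\ge\frac{c}{\sqrt{q\log q}}\;n\log n\,.\]
\item[(ii)] For the coloring model on any $q$-colorable $n$-vertex graph,
\[\tmix\ge\frac{c}{\sqrt{q^3\log q}}\;n\log n\,.\]
\end{enumerate}
\end{maintheorem}

\noindent{\bf Remark.} The graph with no edges shows that the order $n\log n$ is optimal in both parts.
\medskip

The method also gives a bound for general spin systems, with no dependence on $q$. Call a nonnegative matrix $C=(C_{uv})_{u,v\in V}$ an \emph{influence matrix} for $\mu$ if
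\[
\|\pi_u(\cdot\mid x)-\pi_u(\cdot\mid y)\|_{\rm TV}\le\sum_vC_{uv}\one\{x_v\ne y_v\}\qquad(u\in V,\ x,y\in\Omega)\,.
\]
Throughout, $\|\cdot\|$ denotes the $\ell^2$ operator norm. Hayes \cite{Hayes} used this norm of $C$ to obtain upper bounds on $\tmix$.

\begin{maintheorem}\label{thm-general}
For every $\delta>0$ there is $c(\delta)>0$ with the following property. Let $n$ exceed an absolute constant, and let $\mu$ be a measure on $Q^V$ with $\mu(\sigma_v=a)\le1-\delta$ for all $v$ and $a$. If $C$ is an influence matrix for $\mu$, then
\[\tmix\ge c(\delta)\,\frac{n\log n}{\sqrt{1+\|C\|}}\,.\]
In particular, for $q$-colorings of a graph of maximum degree $\Delta<q$, we have $\tmix\ge c\sqrt{1-\Delta/q}\;n\log n$ with $c>0$ absolute.
\end{maintheorem}

Thus the classical $O(n\log n)$ bound for $q\ge(2+\epsilon)\Delta$ colors (see \cite{Jerrum}) has the right order on every graph, however fast $\Delta$ grows. Also, the adjacency matrix is an influence matrix for any Markov random field. So for heat-bath dynamics with nondegenerate marginals, the loss in the bound of \cite{HS} is reduced to $\sqrt\Delta$.

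The remaining conjecture of \cite{DP} is much easier. A small change to the argument in their appendix proves it with the sharp constant.

\begin{maintheorem}\label{thm-field}
Let $\mu(\sigma)\propto\exp(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v)$ on $\{\pm1\}^V$, with $J_{uv}\ge0$ and $h_v\in\R$ arbitrary. If $n$ exceeds an absolute constant, then $\tmix\ge\frac12n\log n-2n\log\log n$.
\end{maintheorem}

From \cite{DP} we take the initial case distinction according to the spectral gap. As in \cite{HS}, we use complete monotonicity and the spread of disagreements under a greedy coupling. The censoring inequality \cite{PW} used in \cite{DP} is not available here; for colorings it is false \cite{Holroyd}. The main new step is to apply the two-constants theorem of complex analysis to a variance, viewed as a function of time. We combine this with a trade-off, proved separately for each model, between the speed at which disagreements spread and the presence of slowly relaxing local observables.

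\section{Proof of Theorem~\ref{thm-main}}

The idea is as follows. Start the continuous-time chain from $\mu$, and measure the overlap between its initial and current states through many local observables. If these relax at rate at most $\lambda$, the mean overlap decays no faster than $e^{-\lambda t}$. If disagreements spread at rate $K$, the variance of the overlap is polynomially small up to a time of order $\log n/K$. By analyticity, the variance then stays below the squared mean up to a time of order $\log n/\sqrt{K\lambda}$. In our two models $K$ may be large, but only because of vertices carrying an observable whose $\lambda$ is exponentially small in $K$. If such vertices are numerous, we use them to form the overlap. If they are rare, we freeze them.

Until Proposition~\ref{prop-levels}, $\mu$ is an arbitrary measure on $Q^V$. Put $L=\sum_v(I-P_v)$. The kernels $H_t=e^{-tL}$ describe the dynamics in which each site is updated at rate one. Let $d(t)=\max_x\|H_t(x,\cdot)-\mu\|_{\rm TV}$. Each $P_v$ is an orthogonal projection in $L^2(\mu)$, so $L$ is positive semidefinite. Write $x^w$ for the random configuration obtained from $x$ by an update at $w$. With $\sigma\sim\mu$, the Dirichlet form is
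\[
\cE(f)=\langle f,Lf\rangle_\mu=\tfrac12\sum_{w\in V}\E|f(\sigma)-f(\sigma^w)|^2\,.
\]
For vector-valued $f$, the norm $|\cdot|$ is Euclidean, and variances are summed over coordinates.

\begin{lemma}\label{lem-reduce}
Let $n\ge4$. If $d(t)\ge\frac12$, then $\tmix\ge nt-3\sqrt{nt}$. If $\tmix<\frac12n\log n$, then
\begin{equation}\label{eq-poincare}
\var_\mu f\le\log n\cdot\cE(f)\qquad\text{for all }f\,.
\end{equation}
\end{lemma}
\begin{proof}
The number $N$ of updates by time $t$ is Poisson with mean $nt$. If $\tmix<nt-3\sqrt{nt}$, Chebyshev's inequality gives $d(t)\le\frac14+\P(N<\tmix)\le\frac14+\frac19<\frac12$. For the second statement we use the standard bound \cite[Theorem 12.4]{LPW}
\begin{equation}\label{eq-gap}
\tmix\ge(\gap^{-1}-1)\log2\,,\qquad\text{where }\ \gap=\inf_f\frac{\cE(f)}{n\var_\mu f}\,.
\end{equation}
If \eqref{eq-poincare} fails, then $\gap^{-1}>n\log n$, and so $\tmix\ge\frac12n\log n$.
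\end{proof}

In all three theorems we may therefore assume \eqref{eq-poincare}, and we do so from now on.

Let $F\subset V$ have size $m\ge1$, and let $\gamma,\lambda\in(0,1]$. We call functions $g_v:\Omega\to\R^q$, indexed by $v\in F$, a \emph{$(\gamma,\lambda)$-family} if for every $v\in F$,
\[
\E_\mu g_v=0\,,\qquad|g_v|\le1\,,\qquad\E_\mu|g_v|^2\ge\gamma\,,\qquad\cE(g_v)\le\lambda\,\E_\mu|g_v|^2\,.
\]
The associated \emph{overlap} is
\[
R(x,y)=\frac1m\sum_{v\in F}g_v(x)\cdot g_v(y)\in[-1,1]\,.
\]
Let $(X_t)$ be the continuous-time dynamics with $X_0\sim\mu$, and let $X_\infty\sim\mu$ be independent of $X_0$. The next lemma carries a variance bound from short times to long times.

\begin{lemma}\label{lem-analytic}
Let $M,s_0>0$. Suppose that $\var R(X_0,X_s)\le e^{-M}$ for all $s\in[0,s_0]$ and for $s=\infty$. Then for all $t\ge s_0$,
\[
d(t)\ge1-\frac{12}{\gamma^2}\exp\Big(2\lambda t-\frac{Ms_0}{2t}\Big)\,.
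\]
\end{lemma}
\begin{proof}
Write $g_v^a$ for the coordinates of $g_v$. The first two moments of $R(X_0,X_t)$ are
\[
f_1(t)=\frac1m\sum_{v,a}\langle g_v^a,H_tg_v^a\rangle_\mu\,,\qquad
f_2(t)=\frac1{m^2}\sum_{u,v,a,b}\langle g_u^ag_v^b,H_t(g_u^ag_v^b)\rangle_\mu\,.
\]
By the spectral theorem, each of them is a finite sum $\sum_kc_ke^{-\lambda_kt}$ with $c_k,\lambda_k\ge0$. In each case $\sum_kc_k$ is the value at $t=0$, which is at most $1$. For $f_1$, Jensen's inequality gives
\begin{equation}\label{eq-mean}
f_1(t)\ge f_1(0)\exp\big(tf_1'(0)/f_1(0)\big)\ge\gamma e^{-\lambda t}\,.
\end{equation}

The variance $\Phi=f_2-f_1^2$ extends to an entire function with $|\Phi(z)|\le2$ for $\operatorname{Re}z\ge0$. The map $\zeta\mapsto\sqrt{\zeta^2+s_0^2}$ takes the right half-plane conformally onto the right half-plane with $(0,s_0]$ removed. It extends continuously to the imaginary axis, and takes $[-is_0,is_0]$ onto $[0,s_0]$. Hence
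\[\zeta\mapsto\log\Big|\tfrac12\Phi\Big(\sqrt{\zeta^2+s_0^2}\Big)\Big|\]
is subharmonic and nonpositive in the half-plane, with boundary values at most $-M$ on $[-is_0,is_0]$. For $t>s_0$, the harmonic measure of this segment seen from $\zeta=\sqrt{t^2-s_0^2}$ is $\frac2\pi\arcsin(s_0/t)\ge s_0/(2t)$. Comparing with the Poisson integral (the two-constants theorem, \cite[Section 4.3]{Ransford}), we get
\begin{equation}\label{eq-var-long}
\Phi(t)\le2e^{-Ms_0/(2t)}\,.
\end{equation}
This also holds at $t=s_0$, by hypothesis.

The total-variation distance between the laws of $(X_0,X_t)$ and $(X_0,X_\infty)$ is at most $d(t)$. Consider the event $\{R>f_1(t)/2\}$. Since $\E R(X_0,X_\infty)=0$, Chebyshev's inequality yields
\[d(t)\ge1-\frac{4\Phi(t)+4e^{-M}}{f_1(t)^2}\,.\]
Now apply \eqref{eq-mean} and \eqref{eq-var-long}.
\end{proof}

To verify the hypothesis of this lemma, we allow a set $W\subset V$ to be frozen. The \emph{frozen dynamics} $(Y_t)$ updates only the sites of $U=V\setminus W$; it also preserves $\mu$. We couple two processes \emph{greedily}: each site of $U$ is updated at the same times in both, using an optimal coupling of the two conditional laws. Put
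\[
\rho(x,y)=\tfrac1m\#\{v\in F:g_v(x)\ne g_v(y)\}\,,
\]
so that $|R(z,x)-R(z,y)|\le2\rho(x,y)$ for every $z$. Let $\rho_s(x,y)=\E\rho(Y_s,Y_s')$, where $Y$ and $Y'$ are greedily coupled frozen dynamics started from $x$ and $y$. Two couplings will be needed.
\begin{itemize}
\item[(A)] Two frozen dynamics, started from $\sigma\sim\mu$ and from $\sigma^w$, for a given $w\in V$.
\item[(B)] The full dynamics $X$ and the frozen dynamics $Y$, with $X_0=Y_0\sim\mu$.
\end{itemize}
In both couplings, each of the two processes has law $\mu$ at every time. Define
\[
\alpha(s)=\sum_{w\in V}\E\big[\rho_s(\sigma,\sigma^w)^2\big]\,,\qquad\beta(s)=\E\rho(X_s,Y_s)\quad\text{under (B)}\,.
\]

\begin{lemma}\label{lem-short}
For $0\le s\le\log n$,
\[\var R(X_0,X_s)\le24\log n\cdot\sup_{r\le s}\alpha(r)+8\beta(s)\,.\]
Moreover, $\var R(X_0,X_\infty)\le2\log n\cdot\alpha(0)$.
\end{lemma}
\begin{proof}
Use coupling (B), and write $R=R(X_0,X_s)$ and $R'=R(Y_0,Y_s)$. Then $\E(R-R')^2\le2\E|R-R'|\le4\beta(s)$, and so $\var R\le2\var R'+8\beta(s)$.

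Let $H^W_t$ be the frozen semigroup. Fix $x$, and put $f_r=H^W_r[R(x,\cdot)]$. Differentiating $r\mapsto H_r^W(f_{s-r}^2)(x)$ gives
\[
\var(R'\mid Y_0=x)=\int_0^s\sum_{w\in U}\E_x\big[(f_{s-r}(Y_r^w)-f_{s-r}(Y_r))^2\big]\,dr\,.
\]
We have $|f_r(y)-f_r(y')|\le2\rho_r(y,y')$, a bound which does not involve $x$. Averaging over $x\sim\mu$ and using stationarity, we obtain $\E\var(R'\mid Y_0)\le4\int_0^s\alpha(r)\,dr$.

The function $h(x)=\E[R'\mid Y_0=x]$ satisfies $|h(x)-h(y)|\le2\rho_0(x,y)+2\rho_s(x,y)$. Thus $\cE(h)\le4\alpha(0)+4\alpha(s)$. By \eqref{eq-poincare} and the total variance formula,
\[\var R'\le(4s+8\log n)\sup_{r\le s}\alpha(r)\,,\]
which proves the first statement. For the second, note that $R(x,\cdot)$ has mean zero and Dirichlet form at most $2\alpha(0)$, and apply \eqref{eq-poincare}.
\end{proof}

Given the family $(g_v)_{v\in F}$ and the set $W$, we say that \emph{disagreements grow at rate $K$} if for all $0\le s\le\log n$,
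\begin{equation}\label{eq-growth}
\alpha(s)\le(\log n)^5e^{Ks}\frac n{m^2}\qquad\text{and}\qquad\beta(s)\le(\log n)^5e^{Ks}\sqrt{\frac{|W|+1}m}\,.
\end{equation}

\begin{corollary}\label{cor-criterion}
Let $n$ exceed an absolute constant, and let $(\log n)^{-1/2}\le\epsilon\le\frac18$. Consider a $(\gamma,\lambda)$-family with $m\ge n^{3/4}$ and a set $W$ with $|W|\le n^{-\epsilon}m$. If disagreements grow at rate $K\ge16$, then
\[
d\Big(\frac{\epsilon\log n}{32\sqrt{K\lambda}}\Big)\ge1-\frac{12}{\gamma^2}\exp\Big(-\frac{\epsilon\log n}8\sqrt{\frac\lambda K}\,\Big)\,.
\]
\end{corollary}
\begin{proof}
Put $M=\frac\epsilon8\log n$ and $s_0=M/K$. We have $n/m^2\le n^{-\epsilon/2}$ and $(|W|+1)/m\le2n^{-\epsilon}$. By Lemma~\ref{lem-short}, for $s\le s_0$ and for $s=\infty$,
\[
\var R(X_0,X_s)\le36(\log n)^6n^{\epsilon/8-\epsilon/2}\le e^{-M}\,.
\]
The last step uses $n^{\epsilon/4}\ge e^{\sqrt{\log n}/4}$. Apply Lemma~\ref{lem-analytic} at $t=M/(4\sqrt{K\lambda})$, which is at least $s_0$. The exponent there equals $-\frac32M\sqrt{\lambda/K}$.
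\end{proof}

Everything we need to know about the two models is contained in the following trade-off. Let $K_q=c_0\,q\log q$ for the Potts model and $K_q=c_0\,q^3\log q$ for colorings, where $c_0$ is a large absolute constant.

\begin{proposition}\label{prop-levels}
Consider either model, with $n\ge n_0(q)$, and assume \eqref{eq-poincare}. There are sets $V=W_0\supset W_1\supset W_2\supset\cdots$ with the following property. Whenever $W_j$ is nonempty, there is a $(q^{-2},2^{-j})$-family indexed by $F=W_j$ for which, with $W=W_{j+1}$, disagreements grow at rate $(j+1)K_q$.
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By \eqref{eq-poincare}, a $(\gamma,\lambda)$-family must have $\lambda\ge1/\log n$. Hence $W_j$ is empty once $2^j>\log n$. Put $\epsilon_j=\frac18(j+1)^{-2}$, and let $j$ be the least index with
\[|W_{j+1}|\le n^{-\epsilon_j}|W_j|\,.\]
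Since $\sum_i\epsilon_i<\frac14$, minimality gives $|W_j|\ge n^{3/4}$. In particular $2^j\le\log n$, and so $\epsilon_j\ge(\log n)^{-1/2}$ for large $n$.

Apply Corollary~\ref{cor-criterion} with $\epsilon=\epsilon_j$, $\gamma=q^{-2}$, $\lambda=2^{-j}$ and $K=(j+1)K_q$. The quantity $\epsilon\log n\sqrt{\lambda/K}$ is at least $\sqrt{\log n}\,(\log\log n)^{-3}$ for $n\ge n_0(q)$, so it tends to infinity. Therefore $d(t)\ge\frac12$ at
\[
t=\frac{2^{j/2}}{256\,(j+1)^{5/2}}\cdot\frac{\log n}{\sqrt{K_q}}\,.
\]
The first factor is bounded below by a positive absolute constant, and Lemma~\ref{lem-reduce} completes the proof.
\end{proof}

It remains to prove Proposition~\ref{prop-levels}. Let $e_1,\dots,e_q$ be the standard basis of $\R^q$, and put
\[\xi_v(x)=e_{x_v}-\tfrac1q(1,\dots,1)\,.\]
Both models are invariant under permutations of $Q$, so $\E_\mu\xi_v=0$. Also $|\xi_v|^2=1-\frac1q$. Since $\xi_v$ depends only on the spin at $v$, we have $\cE(\xi_v)=\E_\mu|\xi_v-P_v\xi_v|^2\le\E_\mu|\xi_v|^2$. For $j=0$ we use the family $(\xi_v)_{v\in V}$ in both models.

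\bigskip
\noindent{\bf The Potts model.} We begin with an estimate that is valid for any $\mu$. Write $C_{ST}$ for the submatrix of $C$ with rows in $S$ and columns in $T$.

\begin{lemma}\label{lem-influence}
Let $C$ be an influence matrix, and suppose that each $g_v$ depends only on the spin at $v$. Put $\tau_s=(1+s\|C_{UW}\|)\exp(s\|C_{UU}\|)$. Then $\alpha(s)\le\tau_s^2/m$ and $\beta(s)\le\tau_s\sqrt{|W|/m}$.
\end{lemma}
\begin{proof}
Let $z(s)\in[0,1]^V$ be the vector of disagreement probabilities at time $s$. Take $b=\one_{\{w\}}$ in coupling (A), conditioned on its initial pair, and $b=\one_W$ in coupling (B). In both cases $z(0)\le b$, and $z_W(s)\le b_W$ for all $s$. For $u\in U$, the greedy coupling gives $z_u'\le-z_u+(Cz)_u\le(Cz)_u$. As $C$ is nonnegative, it follows that $z(s)\le B_sb$, where
\[
(B_sb)_U=e^{sC_{UU}}b_U+\int_0^se^{rC_{UU}}C_{UW}b_W\,dr\,,\qquad(B_sb)_W=b_W\,.
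\]
The matrix $B_s$ has norm at most $\tau_s$. Hence
\[
\alpha(s)\le\frac{|B_s^{\mathsf T}\one_F|^2}{m^2}\le\frac{\tau_s^2}m\,,\qquad
\beta(s)\le\frac{\one_F\cdot B_s\one_W}m\le\tau_s\sqrt{\frac{|W|}m}\,.\qedhere
\]
\end{proof}

For the Potts model, put $p_{uv}=1-e^{-J_{uv}}$. Adding the contribution of a neighbor $v$ to the conditional weights at $u$ multiplies each conditional probability by at least $e^{-J_{uv}}$. It therefore changes the law by at most $p_{uv}$ in total variation. Changing the spin at $v$ removes one such contribution and adds another, so $C=2p$ is an influence matrix. Let
\[\theta_v=\P(\sigma^v\ne\sigma)=\cE(\xi_v)\]
be the probability that an update at $v$ changes the spin in equilibrium. The next lemma shows that a set on which the influences are large must contain an almost immobile site.

\begin{lemma}\label{lem-potts}
For every nonempty $U\subset V$,
\[\|p_{UU}\|\le40q\Big(1+\log_2\frac q{\min_{v\in U}\theta_v}\Big)\,.\]
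\end{lemma}
\begin{proof}
Since $(\sqrt3/2)^5<\frac12$, it suffices to prove the following for each integer $k\ge1$:
\begin{equation}\label{eq-potts-goal}
\text{if }\|p_{UU}\|>8qk\,,\text{ then }\theta_v\le q(\sqrt3/2)^k\text{ for some }v\in U\,.
\end{equation}
We use the random-cluster measure $\phi$. It gives $\omega\subset E$ a weight proportional to $q^{\#\text{clusters}}\prod_{e\in\omega}(e^{J_e}-1)$. Recall two standard facts \cite[Chapters 1 and 3]{Grimmett}. First, assigning independent uniform spins to the clusters produces the Potts measure. Second, $\phi$ stochastically dominates independent percolation with edge probabilities $p_e/q$, and is dominated by independent percolation with edge probabilities $p_e$.

Fix $v$. Put $h_a=\sum_uJ_{uv}\one\{\sigma_u=a\}$ and
\[b_v=\E_\mu\big[e^{(h_2-h_1)/2}\mid\sigma_v=1\big]\,.\]
Writing $\pi_a=\pi_v(a\mid\sigma)$, which is proportional to $e^{h_a}$, we get by symmetry
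\begin{equation}\label{eq-theta}
\theta_v=\sum_{a\ne a'}\E\,\pi_a\pi_{a'}\le\sum_{a\ne a'}\E\sqrt{\pi_a\pi_{a'}}=\sum_{a\ne a'}\E\,\pi_ae^{(h_{a'}-h_a)/2}=(q-1)b_v\,.
\end{equation}

Let $\mu'$ and $\phi'$ be the Potts and random-cluster measures on $G-v$. Below, products run over the clusters $\cC$ of the restriction of $\omega$ to $G-v$, and $J_v(\cC)=\sum_{u\in\cC}J_{uv}$. Then
\[
b_v=\frac{\E_{\mu'}e^{(h_1+h_2)/2}}{\E_{\mu'}e^{h_1}}
=\frac{\E_{\phi'}\prod_\cC\frac1q(2e^{J_v(\cC)/2}+q-2)}{\E_{\phi'}\prod_\cC\frac1q(e^{J_v(\cC)}+q-1)}\,.
\]
Summing over the edges at $v$ shows that the marginal of $\phi$ on $G-v$ is $\phi'$ reweighted by the product in the denominator. Hence
\begin{equation}\label{eq-fk}
b_v=\E_\phi\prod_\cC\psi_q(J_v(\cC))\,,\qquad\psi_q(x)=\frac{2e^{x/2}+q-2}{e^x+q-1}\,.
\end{equation}
For $x\ge0$ and $y=e^{x/2}$ we have $2y+q-2\le qy$, and so
\begin{equation}\label{eq-psi}
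\frac1{\psi_q(x)}\ge1+\frac{(y-1)^2}{qy}\ge1+\frac{\cosh(x/2)-1}q\ge\Big(\cosh\frac x2\Big)^{1/q}\ge\Big(\cosh\frac x{2qk}\Big)^k\,.
\end{equation}
The last step uses $\cosh(x+x')\ge\cosh x\cosh x'$ for $x,x'\ge0$.

Now assume $\|p_{UU}\|>8qk$. Consider an auxiliary Ising model on $V$, with couplings $\kappa_{uv}=p_{uv}/(2qk)$ for $u,v\in U$ and $\kappa_{uv}=0$ otherwise. This is the two-state Potts model with couplings $2\kappa$. Let $\tilde b_v$ be the analogue of $b_v$ for this model. Since $\|\kappa\|>4$, Claim~\ref{claim-ising} below provides a site $v$ with $\tilde b_v<\sqrt3/2$. Sites outside $U$ have $\tilde b_v=1$, so $v\in U$. For this $v$, define
\[\Psi(\omega)=\prod_\cC\frac1{\cosh\kappa_v(\cC)}\,,\qquad\kappa_v(\cC)=\sum_{u\in\cC}\kappa_{uv}\,.\]
This function is decreasing in $\omega$, by the same inequality for $\cosh$.

Let $\omega_1,\dots,\omega_k$ be independent percolations with edge probabilities $p_e/(qk)$. As $\psi_2(2x)=1/\cosh x$, formula \eqref{eq-fk} identifies $\tilde b_v$ as the mean of $\Psi$ under the auxiliary random-cluster measure. That measure is dominated by $\omega_i$, because $1-e^{-2\kappa_e}\le p_e/(qk)$. Thus $\E\Psi(\omega_i)\le\tilde b_v$. On the other hand, $\phi$ dominates $\omega_1\cup\dots\cup\omega_k$. Using \eqref{eq-fk}, \eqref{eq-psi} and $J_e\ge p_e$, we conclude that
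\[
b_v\le\E_\phi\Psi^k\le\E\,\Psi(\omega_1\cup\dots\cup\omega_k)^k\le\prod_{i=1}^k\E\Psi(\omega_i)\le(\sqrt3/2)^k\,.
\]
Together with \eqref{eq-theta}, this proves \eqref{eq-potts-goal}.
\end{proof}

\begin{claim}\label{claim-ising}
Let $s\in\{\pm1\}^V$ have law proportional to $\exp(\sum_{\{u,v\}}\kappa_{uv}s_us_v)$, where $\kappa$ is symmetric with zero diagonal and entries in $[0,1]$. Put $\eta_v=\exp(-s_v\sum_u\kappa_{uv}s_u)$, so that $\tilde b_v=\E\eta_v$. If $\E\eta_v\ge\sqrt3/2$ for all $v$, then $\|\kappa\|\le4$.
\end{claim}
\begin{proof}
Conditioning on the spins other than $s_v$ shows that $\E\eta_v^2=1$. Thus $\var\eta_v\le\frac14$, and $\E\eta_u\eta_v\ge\frac34-\frac14=\frac12$ for all $u,v$. For $u\ne v$, condition on the spins other than $s_u$ and $s_v$. The conditional probability of $(s_u,s_v)$, multiplied by $\eta_u\eta_v$, is proportional to $e^{-\kappa_{uv}s_us_v}$. Hence
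\[\E[s_u\eta_u\,s_v\eta_v]=-\tanh(\kappa_{uv})\,\E[\eta_u\eta_v]\le-\tfrac14\kappa_{uv}\,.\]
Let $\varphi\ge0$ be a unit eigenvector of $\kappa$ with eigenvalue $\|\kappa\|$. Then
\[0\le\E\Big(\sum_v\varphi_vs_v\eta_v\Big)^2\le1-\tfrac14\|\kappa\|\,.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-levels} for the Potts model]
For $j\ge1$, let $W_j=\{v:\theta_v\le2^{-j-1}\}$. Since $|\xi_v|^2\ge\frac12$, the functions $(\xi_v)_{v\in W_j}$ form a $(q^{-2},2^{-j})$-family. For $U=V\setminus W_{j+1}$, Lemma~\ref{lem-potts} gives
\[2\|C_{UU}\|\le160q(j+3+\log_2q)\le(j+1)K_q\,.\]
By \eqref{eq-poincare}, every site has $\theta_v\ge1/(2\log n)$. Lemma~\ref{lem-potts}, applied to all of $V$, then gives $\|C_{UW}\|\le\|C\|=O_q(\log\log n)$. Now \eqref{eq-growth} follows from Lemma~\ref{lem-influence}.
\end{proof}

\medskip
\noindent{\bf Proper colorings.} Here the slow observables come from vertices of large degree. For a vertex $v$ with $\deg v\ge1$, put
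\[\bar\xi_v=\frac1{\deg v}\sum_{u\sim v}\xi_u\,.\]
This function has mean zero and $|\bar\xi_v|\le1$. No neighbor of $v$ has color $x_v$, so that coordinate of $\bar\xi_v(x)$ equals $-1/q$. An update changes $\bar\xi_v$ only if it occurs at a neighbor of $v$, and then by at most $\sqrt2/\deg v$. Therefore
\begin{equation}\label{eq-degree}
\E_\mu|\bar\xi_v|^2\ge q^{-2}\,,\qquad\cE(\bar\xi_v)\le\frac1{\deg v}\,.
\end{equation}
In particular, \eqref{eq-poincare} forces the maximum degree to satisfy $\Delta\le q^2\log n$.

If the unfrozen sites have degree at most $D$, the obvious bound on the growth rate is of order $D$. By \eqref{eq-degree} this would only make $K\lambda$ bounded, whereas the choice of $j$ above needs it to decay. We obtain a rate of order $\log D$ by using that both coupled processes are stationary. The argument is in the spirit of the local uniformity method of \cite{DF}.

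\begin{lemma}\label{lem-coloring}
Let $D\ge2$ be an integer, and suppose that all sites of $U=V\setminus W$ have degree at most $D$. Put $A_0=\{w\}$ in coupling \emph{(A)} and $A_0=W$ in coupling \emph{(B)}. In either coupling, the number $N_s$ of disagreements at time $s$ satisfies
\[\E N_s^2\le\big((\Delta+2)|A_0|+\log n\big)^2e^{Ks}\,,\qquad K=256\,q^3\log(4eD)\,.\]
\end{lemma}
\begin{proof}
Write $\Lambda_u(x)$ for the set of colors that do not appear on the neighbors of $u$ in $x$. Write $N(S)$ for the set of vertices with a neighbor in $S$. Let $A=(A_0\cup N(A_0))\cap U$, and let $I_t$ consist of $A$ and all sites of $U$ at which the two processes have disagreed by time $t$.

Any disagreement in $W$ lies in $A_0$. Hence every disagreeing neighbor of a site $u\in U\setminus I_t$ belongs to $I_t$. Such a site $u$ can join $I_t$ only if its two sets $\Lambda_u$ differ, which requires a disagreeing neighbor. So $I_t$ always lies in the collection $\mathcal I$ of sets $I$ with $A\subset I\subset U$ such that every connected component of $I$ meets $A$. We may assume $A\neq\emptyset$, since otherwise $I_t$ stays empty. A breadth-first search from $A$ encodes each $I\in\mathcal I$ of size $k$ by a binary string of length $Dk$ with $k-|A|$ ones. There are thus at most $\binom{Dk}k\le(eD)^k$ such sets.

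Put $r_k=8q^2(k\log(4eD)+4\log n)$. Call a coloring $x$ \emph{bad} if there are $I\in\mathcal I$, $S\subset I$ and a color $a$ such that, with $T=N(S)\cap U$,
\begin{equation}\label{eq-bad}
\#\{u\in T:a\in\Lambda_u(x)\}>r_{|I|}\qquad\text{and}\qquad\#\{u\in T:x_u=a\}\le|I|\,.
\end{equation}

We first show that bad colorings are rare. Fix $I,S,a$, and let $k=|I|$. As $G$ is $q$-colorable, we can fix a partition of $T$ into $q$ independent sets. On the event \eqref{eq-bad}, one of the parts contains at least $r_k/q$ sites with $a\in\Lambda_u$. Fix a part and condition on all colors outside it. The sets $\Lambda_u$ for $u$ in this part are then determined, and the colors of these sites are independent and uniform on their sets. If at least $r_k/q$ of the sets contain $a$, then the number of these sites colored $a$ has mean at least $r_k/q^2\ge2k$. By Chernoff's bound, this number is at most $k$ with probability at most $e^{-r_k/(8q^2)}$. Summing over the part and over $a$, $S$ and $I$, we get
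\begin{equation}\label{eq-bad-prob}
\mu(\text{bad})\le\sum_{k\ge1}q^2\,2^k(eD)^k\,(4eD)^{-k}n^{-4}\le q^2n^{-4}\,.
\end{equation}

Next, let $x,y$ be the states of the two processes at time $t$, write $I=I_t$, and suppose that neither state is bad. Fix a color $a$, and put $S=\{v\in I:y_v=a\}$ and $T=N(S)\cap U$. If $u\in U\setminus I$ and $a\in\Lambda_u(x)\setminus\Lambda_u(y)$, then $u$ has a disagreeing neighbor of color $a$ in $y$, and so $u\in T$. Every $u'\in T$ has $y_{u'}\ne a$, because $y$ is proper. So every $u'\in T$ with $x_{u'}=a$ is a disagreement, and lies in $I$. The second condition in \eqref{eq-bad} therefore holds, and the first must fail. It follows that at most $r_{|I|}$ sites $u\in U\setminus I$ have $a\in\Lambda_u(x)\setminus\Lambda_u(y)$. Summing over $a$ and exchanging the roles of $x$ and $y$, we see that $I_t$ gains a site at rate at most $2q\,r_{|I|}$.

Put $Z_t=|I_t|+|A_0|+\log n$, so that $N_t\le Z_t\le3n$. When neither state is bad, $Z_t$ increases by one at rate at most $\frac K4Z_t$. In any case its rate of increase is at most $n$. Each process has law $\mu$ at time $t$, so \eqref{eq-bad-prob} and $2Z_t+1\le3Z_t$ give
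\[
\frac d{dt}\E Z_t^2\le\tfrac34K\,\E Z_t^2+9n^2\cdot2q^2n^{-4}\le K\,\E Z_t^2\,.
\]
Since $Z_0\le(\Delta+2)|A_0|+\log n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-levels} for colorings]
For $j\ge1$, let $W_j=\{v:\deg v\ge q^22^j\}$. By \eqref{eq-degree}, the functions $(\bar\xi_v)_{v\in W_j}$ form a $(q^{-2},2^{-j})$-family. For any $j\ge0$, apply Lemma~\ref{lem-coloring} with $W=W_{j+1}$ and $D=q^22^{j+1}$. Then $K\le(j+1)K_q$.

Each site affects at most $\Delta+1$ members of the family, so in either coupling the value of $\rho$ at time $s$ is at most $(\Delta+1)N_s/m$. By Jensen's inequality and $\Delta\le q^2\log n$,
\[
\alpha(s)\le O_q(\log^4n)\,e^{Ks}\frac n{m^2}\,,\qquad\beta(s)\le O_q(\log^2n)\,e^{Ks/2}\,\frac{|W|+1}m\,.
\]
Since $W\subset F$, we have $(|W|+1)/m\le2$, and \eqref{eq-growth} follows for $n\ge n_0(q)$.
\end{proof}

\section{Proof of Theorem~\ref{thm-general}}

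Assume \eqref{eq-poincare}. Let $\mu_v\in\R^q$ be the law of $\sigma_v$, and put $g_v(x)=(e_{x_v}-\mu_v)/\sqrt2$. Then $|g_v|\le1$ and
\[\E_\mu|g_v|^2=\tfrac12\Big(1-\sum_a\mu_v(a)^2\Big)\ge\frac\delta2\,.\]
As $g_v$ depends only on the spin at $v$, we also have $\cE(g_v)\le\E_\mu|g_v|^2$. So $(g_v)_{v\in V}$ is a $(\delta/2,1)$-family. Take $W=\emptyset$. By Lemma~\ref{lem-influence}, disagreements grow at rate $K=16(1+\|C\|)$.

Suppose first that $\log n\ge64\sqrt K\log(96/\delta^2)$. Corollary~\ref{cor-criterion} with $\epsilon=\frac18$ gives $d(t)\ge\frac12$ at $t=\log n/(256\sqrt K)$. Here $t\ge1$, so Lemma~\ref{lem-reduce} gives $\tmix\ge nt/2$. In the opposite case, $\log n/\sqrt K$ is bounded in terms of $\delta$, and we only need a bound of order $n$. Testing with $g_v$ shows that $\gap\le1/n$, so \eqref{eq-gap} gives $\tmix\ge(n-1)\log2$.

For colorings we may take $\delta=\frac12$. Let $x,y$ be proper colorings, labeled so that $|\Lambda_u(x)|\ge|\Lambda_u(y)|$. The two conditional laws at $u$ are at distance $|\Lambda_u(x)\setminus\Lambda_u(y)|/|\Lambda_u(x)|$. The numerator is at most the number of disagreeing neighbors of $u$, and the denominator is at least $q-\Delta$. Hence the adjacency matrix divided by $q-\Delta$ is an influence matrix, and it satisfies $1+\|C\|\le q/(q-\Delta)$. \qed

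\section{Proof of Theorem~\ref{thm-field}}

We follow the appendix of \cite{DP}, restricting the statistic to sites where the field does not favor the initial spin. Assume \eqref{eq-poincare}. After reversing all spins and fields if necessary, the set $F=\{v:\mu(\sigma_v=-1)\ge\frac12\}$ has at least $n/2$ elements. Let $S(x)$ be the number of minus spins of $x$ in $F$. Then $\E_\mu S\ge n/4$, and $\var_\mu S\le n\log n$ by \eqref{eq-poincare}.

Put $t=\frac12\log n-\log\log n$. Run $X^+$ from the all-plus configuration and $X$ from $\mu$ under the monotone coupling, so that $X^+_t\ge X_t$. Let $N$ be the number of sites of $F$ that are minus in $X_0$ and are not updated by time $t$. These sites are plus in $X_t^+$ and minus in $X_t$, so
\[S(X_t^+)\le S(X_t)-N\,.\]
Given $X_0$, the variable $N$ is binomial with parameters $S(X_0)$ and $e^{-t}=\log n/\sqrt n$. By Chebyshev's inequality, with probability $1-o(1)$ we have
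\[S(X_0)\ge\frac n5\,,\qquad N\ge\frac{\sqrt n\log n}6\,,\qquad S(X_t)\le\E_\mu S+\frac{\sqrt n\log n}{12}\,.\]
On this event, $S(X_t^+)\le\E_\mu S-\frac1{12}\sqrt n\log n$. Under $\mu$, the same inequality has probability $o(1)$. Thus $d(t)=1-o(1)$, uniformly in the graph, couplings and fields, and Lemma~\ref{lem-reduce} completes the proof. \qed

\begin{remark*}
The constants in Theorem~\ref{thm-main} depend on $q$, and we do not know whether they have to. For colorings, Theorems~\ref{thm-main} and~\ref{thm-general} leave open a bound that is uniform in $q$ when $q\to\infty$ with $q\le(1+o(1))\Delta$. For antiferromagnetic or mixed couplings we have only Theorem~\ref{thm-general}.
\end{remark*}

\end{document}
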